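\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\X{{\mathcal X}}
\def\U{{\mathcal U}}
\def\P{{\mathcal P}}
\def\K{{\mathcal K}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\So}{S_{\mathrm{out}}}

\begin{document}
\title[Generic geodesic flows are ergodic with zero entropy]
{Generic $C^1$ Riemannian metrics have ergodic geodesic flows with zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Riemannian metrics of class $C^{1,\alpha}$, $0\le\alpha<1/2$, on a closed connected manifold of dimension at least two. We show that the generic metric has a well defined geodesic flow, that this flow has zero entropy with respect to the Liouville measure, and that it is ergodic. Thus the theorems of Oxtoby--Ulam and Katok--Stepin hold for geodesic flows, even near metrics of negative curvature. As a consequence we obtain the ergodic hypothesis for Newton's equation with a generic $C^{1,\alpha}$ potential on a flat torus or a surface, at generic energies above the maximum of the potential.
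\end{abstract}

\maketitle

\section{Introduction}

The study of generic conservative dynamics began in 1941, when Oxtoby and Ulam proved that the generic volume-preserving homeomorphism of a compact connected manifold of dimension at least two is ergodic \cite{OU}. Katok and Stepin later showed that it also has zero measure-theoretic entropy \cite{KS}. For area-preserving diffeomorphisms of surfaces, the Ma\~n\'e--Bochi theorem says that the $C^1$-generic map is Anosov or has zero entropy \cite{Bo}. Versions of this dichotomy were obtained by Bessa and Dias for Hamiltonians with two degrees of freedom \cite{BD}, and by Avila, Crovisier and Wilkinson in higher dimension \cite{ACW}.

Recently Bobok, \v Cin\v c, Oprocha and Troubetzkoy proved that the generic continuous Lebesgue measure-preserving interval map has zero measure-theoretic entropy, although its topological entropy is infinite \cite{BCOT}. Their proof separates the question into two parts. The entropy of a fixed partition over a fixed time is continuous in the uniform topology, so zero entropy is a $G_\delta$ condition. It then suffices to find a dense set of systems with small entropy, and these may look nothing like the generic one.

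We apply this scheme to geodesic flows. Here the perturbations used in the works above are not available. A change of the metric near a point affects the geodesics through that point in all directions, so no perturbation is local in the phase space. For this reason even the closing lemma is difficult. It was proved in the $C^1$ topology on metrics by Rifford \cite{Ri}, and Bessa and Torres deduced the generic density of closed geodesics \cite{BT}. Particular metrics with ergodic flows were built on surfaces by Donnay \cite{Do} and by Burns and Gerber \cite{BG}, and on three-manifolds by Katok and Burns \cite{KB}. Erchenko and Katok constructed negatively curved surfaces with arbitrarily small Liouville entropy \cite{EK}. None of these constructions approximates an arbitrary metric. To our knowledge, the following problem has been open in every $C^r$ topology with $r\ge1$: \emph{is there an Oxtoby--Ulam theorem, or a Katok--Stepin theorem, for geodesic flows?} We answer both questions positively for $1\le r<3/2$.

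Let $M$ be a closed connected smooth manifold of dimension $d\ge2$, and fix $0\le\alpha<1/2$. We write $c^{1,\alpha}$ for the closure of the smooth functions, or tensors, in the $C^{1,\alpha}$ norm; thus $c^{1,0}=C^1$. Throughout, $\X$ denotes either of the following Baire spaces:
\begin{itemize}
\item the space of all Riemannian metrics of class $c^{1,\alpha}$;
\item the conformal class $\{e^{2u}g_0:u\in c^{1,\alpha}(M)\}$ of a smooth locally conformally flat metric $g_0$, for example any smooth metric on a surface.
\end{itemize}
The geodesic equation of $g\in\X$ has continuous coefficients. Let $\U$ be the set of $g\in\X$ for which it has a unique solution for every initial condition. For $g\in\U$ we denote the geodesic flow by $\varphi_g$, the normalized Liouville measure by $\mu_g$, and the entropy of $\varphi_g^1$ with respect to $\mu_g$ by $h(g)$.

\begin{theorem}\label{thm1}
The set $\{g\in\U:h(g)=0\}$ is a dense $G_\delta$ subset of $\X$.
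\end{theorem}

\begin{theorem}\label{thm2}
The set $\{g\in\U:\varphi_g\text{ is ergodic for }\mu_g\}$ is a dense $G_\delta$ subset of $\X$.
\end{theorem}

There is no Anosov alternative in Theorem \ref{thm1}. In negative curvature the measure-theoretic and topological pictures are therefore very different.

\begin{corollary}\label{cor:neg}
If $M$ carries a metric of negative curvature, then the generic $g\in\X$ has an ergodic geodesic flow with zero Liouville entropy and positive topological entropy.
\end{corollary}

\begin{proof}
The fundamental group has exponential growth, so every $g\in\X$ has positive volume entropy. By Manning's inequality \cite{Ma} the volume entropy is a lower bound for the topological entropy. The proof of that inequality only needs minimizing segments to be orbits of a continuous flow, so it applies to $g\in\U$. Now use Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

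The two density statements come from a single construction. We scatter small disjoint balls over $M$ and put in each of them a Fresnel lens. This is a radial metric which deflects a geodesic by a tiny angle, where the angle is a sawtooth function of the distance from the geodesic to the center. The slope of the sawtooth acts on Jacobi fields as an impulse of curvature, and it can be large while the lens is $C^{1,\alpha}$-small. If the slope is positive outside a set of very small measure, then most geodesics feel a large constant positive curvature, and the Lyapunov exponents are small. If the slope is everywhere large in absolute value, then the flow is hyperbolic and ergodic.

Several ingredients are classical. Lenses with prescribed deflection are found by Abel inversion \cite{Lu}, and radial scatterers were used by Donnay and Liverani to build ergodic potentials on the two-torus \cite{DL}. Lowering exponents at the price of large changes on a set of small measure is familiar from $L^p$ cocycles \cite{AB}. Our ergodicity proof uses quadratic Lyapunov forms \cite{Le} and adapts the local ergodic theorem of Sinai--Chernov \cite{SC} and Liverani--Wojtkowski \cite{LW}.

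\begin{remark}
A lens is half a derivative smoother than its deflection angle, which explains the restriction $\alpha<1/2$. We prove nothing for $\alpha\ge1/2$. In particular we do not settle the Ma\~n\'e--Bochi dichotomy for $C^2$ metrics. Theorem \ref{thm1} itself is false in the $C^2$ topology, because negative curvature is then an open condition.
\end{remark}

Section \ref{sec:thm1} reduces Theorem \ref{thm1} to the density of smooth metrics with small entropy. These metrics are constructed in Section \ref{sec:lenses}. Theorem \ref{thm2} is proved in Section \ref{sec:thm2}, and Section \ref{sec:mech} treats mechanical systems.

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We identify the unit tangent bundles of all metrics with the bundle $S$ of rays in $TM$, and fix a smooth Riemannian structure on $S$. Each $\mu_g$ has a positive continuous density, which depends continuously on $g$ in the uniform norm. The first lemma is a version of a theorem of Orlicz \cite{Or}.

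\begin{lemma}\label{l:flow}
The set $\U$ is a dense $G_\delta$ subset of $\X$. The map $(g,t,z)\mapsto\varphi_g^t(z)$ is continuous on $\U\times\R\times S$, and $\varphi_g$ preserves $\mu_g$.
\end{lemma}

\begin{proof}
Solutions of the geodesic equation exist by Peano's theorem. They have constant speed, so they extend to all times. By the Arzel\`a--Ascoli theorem, if $g_i\to g$, then any sequence of unit speed $g_i$-geodesics has a subsequence converging to a $g$-geodesic, in $C^1$ on compact intervals.

Let $w_k(g)$ be the supremum of the distances in $S$, at times $|t|\le k$, between two unit speed $g$-geodesics with the same initial condition. By the previous paragraph $w_k$ is upper semicontinuous. It vanishes on smooth metrics. Hence $\U=\bigcap_{k,l}\{w_k<1/l\}$ is a dense $G_\delta$ set. The same compactness gives the continuity. Invariance of $\mu_g$ follows by approximating $g$ with smooth metrics.
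\end{proof}

For a finite partition $\P$ of $S$ and $g\in\U$ put
\[
h_m(g,\P):=\frac1m H_{\mu_g}\Big(\bigvee_{k=0}^{m-1}\varphi_g^{-k}\P\Big).
\]
Fix an increasing sequence of finite partitions $\P_i$ whose diameters tend to zero and whose elements have boundaries of zero volume. Then $h(g)=\sup_i\inf_m h_m(g,\P_i)$, see \cite[Chapter 4]{Wa}.

\begin{proposition}\label{p:cont}
For all $i$ and $m$ the function $g\mapsto h_m(g,\P_i)$ is continuous on $\U$.
\end{proposition}

\begin{proof}
Let $g_l\to g$ in $\U$ and let $P_0,\dots,P_{m-1}\in\P_i$. By Lemma \ref{l:flow}, the indicator function of $\bigcap_k\varphi_{g_l}^{-k}P_k$ converges to that of $\bigcap_k\varphi_g^{-k}P_k$ at every point outside the null set $\bigcup_k\varphi_g^{-k}\partial P_k$. The densities of $\mu_{g_l}$ converge uniformly. So the measures of these finitely many sets converge.
\end{proof}

The next proposition is proved in Section \ref{sec:lenses}.

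\begin{proposition}\label{p:small}
For every $\beta>0$ the smooth metrics with $h(g)<\beta$ are dense in $\X$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
We argue as in \cite{BCOT}. We have
\[
\{g\in\U:h(g)=0\}=\bigcap_{i,l\ge1}\ \bigcup_{m\ge1}\{g\in\U:h_m(g,\P_i)<1/l\}.
\]
Each union over $m$ is open in $\U$ by Proposition \ref{p:cont}. It contains every $g\in\U$ with $h(g)<1/l$, so it is dense by Proposition \ref{p:small}. Lemma \ref{l:flow} and Baire's theorem complete the proof.
\end{proof}

\section{Constructions of metrics with small entropy}\label{sec:lenses}

Let $\rho>0$. A \emph{profile} is a Lipschitz function $\Delta:[0,\infty)\to\R$ which vanishes outside $[\rho/2,\rho]$. We always write $\delta:=\sup|\Delta|$.

An oriented line in $\R^d$ is given by its unit direction $v$ and its point $y=be$ closest to the origin, where $b\ge0$, $|e|=1$ and $e\perp v$. The \emph{lens map} of $\Delta$ rotates this line about the origin by the angle $\Delta(b)$:
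\begin{equation}\label{e:lens}
e\mapsto e\cos\Delta(b)+v\sin\Delta(b),\qquad v\mapsto v\cos\Delta(b)-e\sin\Delta(b).
\end{equation}
It is the time-one map of a Hamiltonian which is a function of $b=|y\wedge v|$. So it is a bi-Lipschitz homeomorphism preserving the canonical volume on the space of lines.

\begin{lemma}\label{l:lens}
Fix $\rho$ and $\Lambda$. For every profile with Lipschitz constant at most $\Lambda$ and with $\delta$ small enough, there is a positive radial function $\nu\in C^{1,1/2}(\R^d)$, equal to $1$ for $|x|\ge\rho$, with the following properties.
\begin{enumerate}
\item We have $\nu\to1$ in $C^{1,\alpha}$ as $\delta\to0$, and $\nu$ is smooth if $\Delta$ is smooth.
\item The geodesics of $\nu^2|dx|^2$ are determined by their initial conditions.
\item A geodesic which enters the ball $|x|\le\rho$ along a line leaves it along the image of that line under \eqref{e:lens}. The time it spends in the ball is between one half and twice the length of the chord.
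\end{enumerate}
\end{lemma}

\begin{proof}
For $s\ge0$ put $D(s):=\Delta(\sqrt s)/\sqrt s$, with $D(0)=0$, and
\[
\Psi(s):=\frac1{2\pi}\int_\R D(s+k^2)\,dk=\frac1{2\pi}\int_0^\infty D(s+x)\,\frac{dx}{\sqrt x}.
\]
Then $\Psi$ vanishes for $s\ge\rho^2$, it is smooth near $0$, and $|\Psi|\le C\delta$. Its derivative is given by the same formula with the bounded function $D'$ in place of $D$. Translating the kernel $x_+^{-1/2}$ by $\sigma$ changes it by $4\sqrt\sigma$ in $L^1$. Hence $\Psi$ is bounded in $C^{1,1/2}$ in terms of $\rho$ and $\Lambda$, and by interpolation $\Psi'\to0$ uniformly as $\delta\to0$. We assume $|2s\Psi'(s)|\le1/2$.

The relation $r^2=se^{-2\Psi(s)}$ now defines $s$ as a $C^{1,1/2}$ function of $r^2=|x|^2$. Put $\nu:=e^{\Psi(s)}$, so that $s=r^2\nu^2$. The function $\nu$ is bounded in $C^{1,1/2}$ and tends uniformly to $1$. Since $\alpha<1/2$, this gives (1).

Along a unit speed geodesic let $p:=\nu^2\dot x$. Then $|p|=\nu$ and $\dot p=\nabla\nu/\nu$. So $x\wedge p$ is constant, and the motion is planar. Put $b:=|x\wedge p|$ and $m:=\langle x,p\rangle$, and let $\vartheta$ be the polar angle. Then $s=b^2+m^2$, and
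\[
\dot m=1+\frac{r\nu'(r)}{\nu(r)}=\frac1{1-2s\Psi'(s)},\qquad \dot\vartheta=\frac bs .
\]
The first equation is a scalar equation for $m$ with a positive continuous right hand side, so it has unique solutions. This proves (2). Inside the ball $m$ runs over an interval whose length is that of the chord, which gives the bound on the time. Finally,
\[
\frac{d\vartheta}{dm}=\frac b{b^2+m^2}-2b\Psi'(b^2+m^2).
\]
The first term is the one for a straight line. The integral of the second is
\[
-\frac b\pi\iint_{\R^2}D'(b^2+m^2+k^2)\,dk\,dm=bD(b^2)=\Delta(b).\qedhere
\]
\end{proof}

A \emph{lens system} consists of a smooth metric $g_1\in\X$, a radius $\rho$, and finitely many points $p_j$ such that the balls $B(p_j,2\rho)$ are disjoint and Euclidean for $g_1$. Given a profile, let $g_\Delta\in\U$ be obtained by inserting the metric of Lemma \ref{l:lens} in each ball.

It is convenient to replace $\varphi_{g_\Delta}$ by the \emph{broken flow} $\psi$. An orbit of $\psi$ follows a $g_1$-geodesic until it reaches its closest point to some $p_j$ inside $B(p_j,2\rho)$. At this moment, which we call an \emph{encounter}, we apply \eqref{e:lens} and continue along the new line. We denote the successive encounter times by $t_k$ and the corresponding data by $b_k$ and $e_k$. An encounter is \emph{active} if $\rho/2\le b_k\le\rho$.

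The flow $\psi$ preserves $\mu_1:=\mu_{g_1}$. Let $\So$ be the part of $S$ lying over the complement of the closed balls $\bar B(p_j,\rho)$. By Lemma \ref{l:lens}, the flows $\psi$ and $\varphi_{g_\Delta}$ have the same orbits in $\So$, and their times differ by a factor of at most two.

If $I$ is a time interval of length one and $B\subset[0,3\rho/2]$ is a Borel set, then
\begin{equation}\label{e:flux}
\mu_1\{z:\text{the orbit of $z$ has an encounter with }t_k\in I,\ b_k\in B\}\le C|B|,
\end{equation}
where $C$ depends only on the lens system. Indeed, for $I=[0,\rho]$ this is a Euclidean computation, and the general case follows from the invariance of $\mu_1$.

The transverse derivative of $\psi$ is described by normal Jacobi fields $J$. We write them in a parallel orthonormal frame, which we carry across each encounter by the rotation \eqref{e:lens}. Thus $J(t)$ and $e_k$ are vectors of $\R^{d-1}$. Between active encounters $J''+R(t)J=0$, where $R$ is the curvature operator of $g_1$. Differentiating \eqref{e:lens}, we find at an active encounter that $db_k=\langle e_k,J(t_k\pm)\rangle$ and
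\begin{equation}\label{e:jump}
(J,J')(t_k+)=\big(J,\ J'-\Delta'(b_k)\langle e_k,J\rangle e_k\big)(t_k-)+O(\delta)\,|(J,J')(t_k-)| .
\end{equation}
The constant in $O(\delta)$ depends only on $\rho$.

We now place the lenses so that every orbit meets them evenly. Fix a smooth function $a:\R\to[0,1]$, supported in $[1/2,1]$ and not identically zero, and write $a_k:=a(b_k/\rho)$.

\begin{lemma}\label{l:place}
For every smooth $g\in\X$ there is $\kappa>0$ with the following property. Let $T\ge1$ and $\eps>0$. For every small $\rho$ there is a lens system such that $g_1\to g$ in $\X$ as $\rho\to0$, the sectional curvatures of $g_1$ lie in $[-\kappa,\kappa]$, and the following holds with some $c>0$. If $\delta$ is small enough, then along every orbit of $\psi$ the encounters are at least $5\rho$ apart, and
\begin{equation}\label{e:even}
\Big\|\,c\sum_{t_k\in I}a_k\,e_k\otimes e_k-|I|\,\Id\,\Big\|\le\eps
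\end{equation}
for every interval $I$ of length at most $T$.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $\rho$.

{\bf I. Flattening.} Around each point choose a chart in which $g_{ij}=\delta_{ij}+O(|x|^2)$, with uniform bounds on the derivatives. Normal coordinates will do. If $\X$ is a conformal class, we use instead a conformal chart, normalized by a M\"obius transformation.

Suppose that the points $p_j$ are at least $10\rho$ apart. Using a cutoff function, let $g_1$ be a convex combination of $g$ and $|dx|^2$ which equals $|dx|^2$ on $B(p_j,2\rho)$ and equals $g$ outside the balls $B(p_j,3\rho)$. Then $g_1\in\X$, and $\|g_1-g\|_{C^l}\le C\rho^{2-l}$ for $l=0,1,2$. This gives $\kappa$ and the convergence $g_1\to g$. The return time to the same ball is bounded below independently of $\rho$, so encounters are at least $5\rho$ apart.

{\bf II. A random choice of centers.} Put $L:=\rho^{-1/4}$ and $N:=\lfloor L\rho^{1-d}\rfloor$. Let $X_1,\dots,X_N$ be independent points of $M$, uniformly distributed for the volume of $g$. Discard $X_i$ if it is within $10\rho$ of some $X_l$ with $l<i$. The remaining points are the $p_j$.

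Fix a unit speed $g$-geodesic $\gamma:[0,T+2]\to M$ with a parallel normal frame, and a Lipschitz function $\chi$ with values in $[0,1]$ and support in $(0,T+2)$. For $p\in M$ let
\[
Y(p):=\sum\chi(t)\,a(|y|/\rho)\,\frac{y\otimes y}{|y|^2},
\]
where the sum runs over the pairs $(t,y)$ with $y\perp\dot\gamma(t)$, $|y|\le\rho$ and $\exp_{\gamma(t)}y=p$. There are at most $C$ such pairs, and $Y$ vanishes outside a set of volume $C\rho^{d-1}$. The normal exponential map has Jacobian $1+O(\rho)$, so
\[
\mathbb E\,Y(X_i)=c_0\rho^{d-1}\Big(\int\chi\cdot\Id+O(\rho)\Big),
\]
where $c_0>0$ depends only on $a$ and $g$. The following three statements hold outside an event of probability $C\exp(-L^{1/3}/C)$:
\begin{enumerate}
\item[(i)] $\|\sum_iY(X_i)-c_0L\int\chi\cdot\Id\|\le CL^{2/3}$;
\item[(ii)] at most $CL$ of the $X_i$ are within $15\rho$ of $\gamma$;
\item[(iii)] at most $L^{2/3}$ discarded points are within $5\rho$ of $\gamma$.
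\end{enumerate}
The first two follow from Bernstein's inequality. For (iii), reveal the points in order. As long as the bound in (ii) holds, the conditional probability that $X_i$ is within $5\rho$ of $\gamma$ and is discarded is at most $CL\rho^d$. So the number of such points is dominated by a binomial variable with mean $CL^2\rho$, and this mean tends to zero.

Take a $\rho^2$-net of initial conditions for $\gamma$; its cardinality is polynomial in $1/\rho$. Take also a finite family of functions $\chi$ which approximate the indicator of every subinterval of $[1,T+1]$ from above and from below, within $\eps/2$ in $L^1$. For small $\rho$, a union bound gives points for which (i)--(iii) hold for all these $\gamma$ and $\chi$.

{\bf III. Passing to $\psi$.} Let $\gamma_1$ be a unit speed $g_1$-geodesic, and let $\gamma$ be a geodesic from the net with initial condition within $C\rho^2$ of that of $\gamma_1$. As long as $\gamma_1$ stays within $\rho$ of $\gamma$, it meets at most $CL$ of the balls $B(p_j,3\rho)$, by (ii). It spends time at most $C\rho$ in each of them, and there the Christoffel symbols of $g_1$ and $g$ differ by $O(\rho)$. By Gronwall's inequality, the two curves, their velocities and their frames stay within $CL\rho^2=o(\rho)$ of each other on $[0,T+2]$. If $\delta$ is small, the same is true for the orbit of $\psi$ with the initial condition of $\gamma_1$.

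Consequently, the sum of the terms $\chi(t_k)a_k\,e_k\otimes e_k$ over the encounters of this orbit with $p_j$ is $Y(p_j)+o(1)$, and at most $CL$ centers contribute. With $c:=1/(c_0L)$, statements (i) and (iii) give
\[
c\sum_k\chi(t_k)a_k\,e_k\otimes e_k=\int\chi\cdot\Id+o(1)\qquad\text{as }\rho\to0 .
\]
The terms are positive semidefinite. So \eqref{e:even} follows from the choice of the functions $\chi$ and a shift of time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
Let $g\in\X$ be smooth and let $\omega\ge1$ be large. Choose a lens system with $g_1$ close to $g$, using Lemma \ref{l:place} with $T=\omega$ and $\eps=\omega^{-3}$.

For small $\eta>0$ let $G$ be a smooth $1$-periodic function with $|G|\le1$, $|G'|\le2/\eta$, and $G'=1$ outside $[0,\eta]+\Z$. For small $\theta>0$ define
\[
\Delta(b):=c\,\omega^2\theta\,a(b/\rho)\,G(b/\theta),\qquad\text{so that}\qquad
\Delta'(b)=c\,\omega^2a(b/\rho)\,G'(b/\theta)+O(\theta).
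\]
For fixed $\eta$, the metric $g_\Delta$ is smooth and tends to $g_1$ as $\theta\to0$, by Lemma \ref{l:lens}. Below, $C$ does not depend on $\eta$ or $\theta$.

Let $W(z)$ be the linear map $(J,J')(0)\mapsto(J,J')(T)$ along the $\psi$-orbit of $z$. There are at most $C$ encounters in $[0,T]$, so \eqref{e:jump} gives $\|W\|\le(C/\eta)^C$ everywhere. Call $z$ \emph{exceptional} if $b_k/\theta\in[0,\eta]+\Z$ for some active encounter in $[0,T]$. By \eqref{e:flux} the exceptional set has measure at most $C\eta$.

Suppose that $z$ is not exceptional. Up to an error which tends to zero uniformly with $\theta$, the map $W(z)$ is obtained by solving $J''+RJ=0$ with $J$ continuous and with jumps $-c\,\omega^2a_k\langle e_k,J\rangle e_k$ of $J'$. For such a solution put
\[
E(t):=c\,\omega^2\sum_{0<t_k\le t}a_k\,e_k\otimes e_k-\omega^2t\,\Id,\qquad Z:=J'+EJ .
\]
By \eqref{e:even} we have $\|E\|\le1/\omega$. The function $Z$ is continuous, and
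\[
J'=Z-EJ,\qquad Z'=-(\omega^2+R)J+EZ-E^2J .
\]
So the quantity $A:=(\omega^2|J|^2+|Z|^2)^{1/2}$ satisfies
\[
(\log A)'\le\|E\|+\frac{\kappa+\|E\|^2}{2\omega}\le\frac{\kappa+2}\omega .
\]
Since $T=\omega$, we get $\|W(z)\|\le4\omega e^{\kappa+2}$ for small $\theta$.

Let $\lambda_\psi\ge0$ be the top Lyapunov exponent of $\psi$. By subadditivity,
\[
\int\lambda_\psi\,d\mu_1\le\frac1T\int\log\|W\|\,d\mu_1\le\frac{\log(4\omega)+\kappa+2}\omega+C\eta\log\frac C\eta .
\]
The right hand side is as small as we wish if we choose first $\omega$ and then $\eta$.

Finally, let $\lambda_\Delta$ be the top exponent of $\varphi_{g_\Delta}$. On $\So$ we have $\lambda_\Delta\le2\lambda_\psi$ and $\mu_{g_\Delta}\le2\mu_1$. Every orbit of $\varphi_{g_\Delta}$ spends asymptotically at least half of its time in $\So$, and $\lambda_\Delta$ is invariant. Hence $\int\lambda_\Delta\,d\mu_{g_\Delta}\le8\int\lambda_\psi\,d\mu_1$. Ruelle's inequality \cite{Ru} bounds the entropy of a smooth map by the integral of the sum of its positive exponents. Therefore $h(g_\Delta)\le16d\int\lambda_\psi\,d\mu_1$, which proves the proposition.
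\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Fix a smooth $g\in\X$, and let $\kappa$ be given by Lemma \ref{l:place}. Choose $\tau>0$ with $48d(\kappa+1)\tau^2\le1$. Fix a lens system given by that lemma for $T=1$ and $\eps=\tau/2$, with $g_1$ close to $g$ and $5\rho<\tau$. We use the profile
\[
\Delta(b):=\Lambda\dist(b,\theta\Z)\qquad\text{for }\rho/2\le b\le\rho,
\]
where $\Lambda$ is large and $\rho/2$ is an integer multiple of $\theta$. For fixed $\Lambda$ we have $\delta=\Lambda\theta/2\to0$ and $g_\Delta\to g_1$ as $\theta\to0$. We will show that $\psi$ is ergodic.

Let $\K\subset[\rho/2,\rho]$ be the finite set of corners of $\Delta$. An encounter is \emph{singular} if $b_k\in\K$. A \emph{branch} of an orbit is a choice, at each encounter, of a maximal closed interval containing $b_k$ on which $\Delta$ is affine. The choice is forced at nonsingular encounters. Replacing $\Delta$ by the chosen affine functions, we obtain smooth maps between transversals along the orbit. Their derivatives satisfy \eqref{e:jump}, with $\Delta'(b_k)\in\{0,\pm\Lambda\}$ the chosen slope.

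A \emph{rest point} is a point of $S$ lying over the complement of the closed balls $\bar B(p_j,2\rho)$. A \emph{rest time} of an orbit is a time at which it is at a rest point. Every interval of length $5\rho$ contains a rest time, and rest times are at distance at least $\rho$ from active encounters. For a Jacobi field we write $Q:=\langle J,J'\rangle$.

\begin{lemma}\label{l:energy}
If $\Lambda$ is large enough and then $\theta$ is small enough, the following holds. Let $J$ be a Jacobi field along a branch. Let $s<t$, where each of $s,t$ is a rest time or an encounter time. Assume that $t-s\ge\tau$, or that $J(s+)=0$, or that $J(t-)=0$. Then
\[
Q(t-)-Q(s+)\ge\frac14H,\qquad\text{where }H:=\int_s^t\big(|J|^2+|J'|^2\big).
\]
\end{lemma}

\begin{proof}
The constants $C$ depend only on the lens system. All sums run over the active encounters in $(s,t)$. Let $m_k$ be the supremum of $|J|^2+|J'|^2$ on $(t_k-\rho,t_k+\rho)$. These intervals are disjoint and lie in $(s,t)$, and on each half of them $J$ solves the Jacobi equation. Hence $\sum m_k\le CH$.

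If the chosen slope at $t_k$ is $\pm\Lambda$, in particular if $a_k>0$, then \eqref{e:jump} gives
\begin{equation}\label{e:pin}
|\langle e_k,J(t_k-)\rangle|\le C\sqrt{m_k}/\Lambda .
\end{equation}
The jump of $Q$ at $t_k$ is $-\Delta'(b_k)\langle e_k,J(t_k-)\rangle^2+O(\delta m_k)$. Between encounters $Q'=|J'|^2-\langle RJ,J\rangle$. Therefore
\begin{equation}\label{e:Q}
Q(t-)-Q(s+)\ge\int_s^t|J'|^2-\kappa\int_s^t|J|^2-C(\Lambda^{-1}+\delta)H .
\end{equation}

For an open interval $I\subset(s,t)$ of length at most $\tau$, the oscillation $o_I$ of $J$ on $I$ satisfies
\[
o_I^2\le2\tau\int_I|J'|^2+C\delta^2\sum_{t_k\in I}m_k .
\]
If $|I|=\tau$, then \eqref{e:even} gives $c\sum_{t_k\in I}a_k\le3d\tau/2$ and
\[
|\xi|^2\le\frac{2c}\tau\sum_{t_k\in I}a_k\langle e_k,\xi\rangle^2\qquad\text{for all }\xi\in\R^{d-1}.
\]
Take for $\xi$ any value of $J$ on $I$ and use \eqref{e:pin}. This gives
\[
\sup_I|J|^2\le6d\,o_I^2+C\Lambda^{-2}\sum_{t_k\in I}m_k .
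\]
If $t-s\ge\tau$, we cover $(s,t)$ by such intervals with multiplicity at most two, and obtain
\[
\int_s^t|J|^2\le24d\tau^2\int_s^t|J'|^2+C(\Lambda^{-2}+\delta^2)H .
\]
The same bound holds if $t-s<\tau$ and $J$ vanishes at one end, because then $|J|\le o_{(s,t)}$. By the choice of $\tau$, inserting this bound in \eqref{e:Q} gives $Q(t-)-Q(s+)\ge H/2-C(\Lambda^{-1}+\delta)H$. The lemma follows.
\end{proof}

From now on $\Lambda$ and $\theta$ are fixed as in the lemma, with $g_\Delta$ close to $g_1$, and constants may depend on them. At each rest point we use the transversal disc of dimension $2d-2$ obtained by exponentiating the space of normal Jacobi fields.

\begin{lemma}\label{l:trans}
Along a branch, regard the numbers $b_k$ with $\rho/4\le b_k\le3\rho/2$ as smooth functions of the initial point.
\begin{enumerate}
\item On the transversal at a rest point we have $|db_k|\ge c_1$, where $c_1>0$ is a constant.
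\item For two different encounters, $db_j$ and $db_k$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,t$ be rest or encounter times with $t-s\ge\rho$, and let $J(s+)=0$. The Jacobi equation near the two ends gives $|J'(s+)|+|J'(t-)|\le C\sqrt H$. By Lemma \ref{l:energy},
\[
H/4\le Q(t-)\le C|J(t-)|\sqrt H .
\]
Hence $|J'(s+)|\le C|J(t-)|$. So the linear map $J'(s+)\mapsto J(t-)$ is invertible, with inverse of norm at most $C$. The same holds with time reversed.

For (1), take the rest time and $t_k$ as the two ends, and choose the field with $J=0$ at the rest time and $J=e_k$ at $t_k$. For (2), the field with $J=0$ at $t_j$ and $J=e_k$ at $t_k$ satisfies $db_j=0$ and $db_k=1$, while $db_j$ is not the zero form.
\end{proof}

Along any branch choose rest times $s_i$, $i\in\Z$, with gaps in $[\tau,2\tau]$. The maps $F_i$ between consecutive transversals, and their inverses, are defined on discs of uniform size and have uniformly bounded first and second derivatives. By Lemma \ref{l:energy},
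\[
Q(DF_i\,\xi)-Q(\xi)\ge c_2|\xi|^2
\]
for a constant $c_2>0$. Thus the cone $\{Q\ge0\}$ is forward invariant, and $Q$ grows in it by a definite factor at each step. The cone $\{Q\le0\}$ behaves in the same way backwards. So the sequence $DF_i$ has a uniformly hyperbolic splitting $E^s\oplus E^u$ into spaces of dimension $d-1$, with $Q\ge c_3|\xi|^2$ on $E^u$ and $Q\le-c_3|\xi|^2$ on $E^s$.

By the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}, a branch through a rest point $x$ has stable and unstable discs $V^s(x)$ and $V^u(x)$ of uniform size. The branch orbit of $y\in V^s(x)$ is within $Ce^{-\lambda t}\dist(x,y)$ of the orbit of $x$ at time $t\ge0$, where $\lambda>0$ is a constant, and similarly for $V^u(x)$. By the bounds on $Q$, these discs are uniformly transverse. So if $x,x'$ are close points of one transversal, then $V^s(x)$ and $V^u(x')$ meet within $C\dist(x,x')$ of both.

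We also need the following special case of a theorem of Katok and Strelcyn.

\begin{theorem*}\cite[Parts I and II]{KSt}
Consider a map of a compact manifold with boundary which preserves a smooth volume. Suppose that it is a $C^2$ diffeomorphism off a finite union of compact hypersurfaces, that the first and second derivatives of the map and of its inverse are bounded, and that its Lyapunov exponents are nonzero almost everywhere. Then almost every point has local stable and unstable manifolds, and these form absolutely continuous families.
\end{theorem*}

The theorem applies to the return map of $\psi$ to a finite union of disjoint closed transversal discs of rest points, chosen so that every orbit meets them in bounded time. Indeed, this map is given by finitely many branches. Its singularities lie in the preimages of the boundaries of the discs and in the sets $\{b_k\in\K\}$, which are hypersurfaces by Lemma \ref{l:trans}.

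Fix a continuous function $f$ on $S$. Let $f^+$ and $f^-$ be its forward and backward time averages along $\psi$. They exist and agree on an invariant set $\Omega$ of full measure.

\begin{lemma}\label{l:local}
There is $N>0$ such that, if the orbit of a rest point $z$ has no singular encounter in $[-N,N]$, then $f^+$ is almost everywhere constant near $z$.
\end{lemma}

\begin{proof}
The number $N$ is chosen in step II. Let $U$ be a closed cube around $z$ in its transversal. We take it so small that its points are rest points with no singular encounter in $[-N,N]$. It suffices to show that $f^+$ is almost everywhere constant on $U$. Divide $U$ into cubes of side $r$, which we call \emph{cells}.

{\bf I. The Hopf argument.} Call $x\in U$ \emph{regular} if
\begin{equation}\label{e:reg}
\dist(b_k,\K)>Kr\,e^{-\lambda|t_k|}\qquad\text{for all encounters of its orbit.}
\end{equation}
We choose the constant $K$, independently of $z$, $N$ and $r$, as follows. Let $x,x'$ be regular points in equal or adjacent cells, and let $w$ be the point where $V^s(x)$ and $V^u(x')$ meet. We only use the parts of these discs of radius $Cr$, which contain $w$. For large $K$, condition \eqref{e:reg} ensures that the forward branch orbits of this part of $V^s(x)$ never leave the chosen intervals of linearity of $\Delta$. So they are true orbits, asymptotic to the orbit of $x$. The same holds backwards for $V^u(x')$. Hence $f^+(x)=f^+(w)$ and $f^-(w)=f^-(x')$ whenever $x,x'\in\Omega$.

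For almost every regular $x$, a high forward image of this part of $V^s(x)$ lies in a local stable manifold given by the Katok--Strelcyn theorem. This image is obtained by one of countably many smooth branch maps. So these stable discs form an absolutely continuous family, and so do the unstable ones. It follows that $w\in\Omega$, and thus $f^+(x)=f^+(x')$, for almost every pair $(x,x')$ as above.

Call a cell \emph{good} if its regular points have positive measure, and \emph{bad} otherwise. We have shown that $f^+$ is almost everywhere constant on the regular points of a good cell, and that adjacent good cells have the same constant.

{\bf II. The bad cells have total volume $o(r)$.} Fix $T_1>N$. We thicken $U$ to a flow box and sum \eqref{e:flux} over unit time intervals. This shows that the points of $U$ violating \eqref{e:reg} at some $|t_k|>T_1$ have volume at most $Cr\,e^{-\lambda T_1}$, with $C$ independent of $T_1$. In the same way, all the points which are not regular have volume $O(r)$.

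Let $C_1$ be a large number depending on $T_1$. Let $Z_r$ be the set of points of $U$ having two encounters in $[-T_1-1,T_1+1]$ with $\dist(b_k,\K)\le C_1r$. Near any point of $U$, the orbits follow one of finitely many branches during this time. So Lemma \ref{l:trans}(2) and compactness show that $Z_r$ has volume $O(r^2)$.

Consider a cell which is not contained in $Z_r$. Over bounded time, the numbers $b_k\le3\rho/2$ are Lipschitz functions of the initial point. So, if $C_1$ is large enough, there is at most one encounter in $[-T_1,T_1]$ at which a point of the cell can violate \eqref{e:reg}, and all the other encounters in $[-T_1,T_1]$ are nonsingular throughout the cell. For small $r$, a violation requires $|t_k|>N$.

The corresponding function $b_k$ is smooth on the cell, with second derivatives bounded in terms of $T_1$. By Lemma \ref{l:trans}(1), for small $r$ one of its partial derivatives is bounded away from zero on the whole cell, by a constant independent of $N$ and $T_1$. Hence the set $\{\dist(b_k,\K)\le Kr\,e^{-\lambda N}\}$ fills a fraction at most $C_2e^{-\lambda N}$ of the cell, where $C_2$ is independent of $z$, $N$ and $T_1$. Choose $N$ so that this fraction is at most $1/2$.

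Thus a bad cell either lies in $Z_r$, or has half of its volume filled by points violating \eqref{e:reg} at some $|t_k|>T_1$. The bad cells therefore have total volume at most $2Cr\,e^{-\lambda T_1}+O(r^2)$. Since $T_1$ is arbitrary, this volume is $o(r)$.

{\bf III. Conclusion.} Define $f_r$ on a good cell to be the constant found in step I, and put $f_r=0$ on bad cells. Then $f_r=f^+$ at almost every regular point, so $f_r\to f^+$ in $L^1(U)$ as $r\to0$. The function $f_r$ jumps only across faces of bad cells. By step II its total variation in the interior of $U$ is $r^{-1}o(r)\to0$. So the distributional gradient of $f^+$ vanishes, and $f^+$ is almost everywhere constant on $U$.
\end{proof}

\begin{proposition}\label{p:erg}
The geodesic flow of $g_\Delta$ is ergodic.
\end{proposition}

\begin{proof}
Let $O$ be the open set of points of $\So$ near which $f^+$ is almost everywhere constant. Suppose that the orbit of $z\in\So$ has at most one singular encounter. Then this orbit contains a rest point to which Lemma \ref{l:local} applies. The holonomy of $\psi$ from $z$ to that point is bi-Lipschitz, and $f^+$ is invariant. Hence $z\in O$.

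So every point of $\So\setminus O$ has two singular encounters. By Lemma \ref{l:trans}(2), such points lie in a countable union of submanifolds of codimension two. The manifold $\So$ is connected because $d\ge2$, and a closed subset of this kind is null and does not disconnect it. Therefore $f^+$ is almost everywhere constant on $\So$.

Every orbit meets $\So$, and $f$ was arbitrary, so $\psi$ is ergodic. The flow $\varphi_{g_\Delta}$ has the same orbits in $\So$, so it is ergodic as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\{f_i\}$ be a dense sequence in $C(S)$. By Lemma \ref{l:flow}, the functions
\[
v_{i,m}(g):=\int_S\Big|\frac1m\int_0^mf_i\circ\varphi_g^t\,dt-\int_Sf_i\,d\mu_g\Big|^2d\mu_g
\]
are continuous on $\U$. By the mean ergodic theorem, $\inf_mv_{i,m}(g)$ is the variance of the projection of $f_i$ onto the invariant functions. So the ergodic metrics form the $G_\delta$ set
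\[
\bigcap_{i,l\ge1}\ \bigcup_{m\ge1}\{g\in\U:v_{i,m}(g)<1/l\}.
\]
It is dense by Proposition \ref{p:erg}, since $g_\Delta\in\U$ can be taken arbitrarily close to any smooth $g\in\X$.
\end{proof}

\section{Consequences for mechanical systems}\label{sec:mech}

Let $g_0$ be a smooth locally conformally flat metric on $M$, for instance a flat metric on a torus of dimension $d\ge2$. For $V\in c^{1,\alpha}(M)$ consider Newton's equation
\begin{equation}\label{e:newton}
\nabla_{\dot q}\dot q=-\nabla V(q).
\end{equation}
For $E>\max V$, the energy level $\{\frac12|\dot q|^2+V(q)=E\}$ carries the microcanonical measure. When $V$ is a smooth potential on a flat torus and $E$ is large, KAM theory shows that the flow on this level is not ergodic. In low regularity the situation is the opposite.

\begin{corollary}
For every $V$ in a residual subset of $c^{1,\alpha}(M)$ there is a dense $G_\delta$ set of energies $E\in(\max V,\infty)$ with the following property. Equation \eqref{e:newton} defines a flow on the level of energy $E$, and this flow is ergodic and has zero entropy with respect to the microcanonical measure.
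\end{corollary}

\begin{proof}
Let $\X$ be the conformal class of $g_0$, and let $\mathcal G\subset\X$ be the intersection of the two dense $G_\delta$ sets given by Theorems \ref{thm1} and \ref{thm2}. By the Maupertuis principle, the solutions of energy $E$ are the geodesics of $2(E-V)g_0$, up to the time change $ds=2(E-V)\,dt$. This time change carries the Liouville measure to the microcanonical measure. It preserves uniqueness of solutions and ergodicity, and by Abramov's formula \cite{Ab} it preserves zero entropy. So $E$ has the required property whenever $2(E-V)g_0\in\mathcal G$.

For fixed $E$, the map $V\mapsto2(E-V)g_0$ is a homeomorphism from $\{V:\max V<E\}$ onto $\X$. Hence, for $V$ outside a meager set, we have $2(E-V)g_0\in\mathcal G$ for all rational $E>\max V$. For such a $V$, the set $\{E>\max V:2(E-V)g_0\in\mathcal G\}$ is dense. It is a $G_\delta$ set because it is the preimage of $\mathcal G$ under a continuous map.
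\end{proof}

\end{document}
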